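\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemm}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{ques}[subsection]{Question}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{nota}[subsection]{Notations}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\cM{{\mathcal M}}
\def\ovl{\overline}
\def\ra{\rightarrow}
\def\la{\lambda}
\DeclareMathOperator{\Bran}{Bran}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}

\title{Curves with separated variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that all curves of genus $g$, over $\C$ or over $\ovl{\Q}$, are
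birational to components of curves $A(x)=B(y)$ if and only if $g\le 6$.
\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{1}
\section*{Introduction}

We say that a smooth projective complex curve $C$ has
{\em separated variables} if it is birational to an irreducible component of
$$
A(x)=B(y)
$$
for some nonconstant rational functions $A$ and $B$, of any degrees.
Hyperelliptic curves and Fermat curves are examples. The classical normal
forms of cubic and quartic equations give more.

\begin{prop}
\label{prop:four}
Every curve of gonality at most $4$ is birational to an irreducible curve
$A(x)=B(y)$.
\end{prop}

\begin{proof}
Let $y$ be a function on $C$ of degree $m\in\{2,3,4\}$, and let $\Tr$ be the
trace to $\C(y)$. Choose a function $\xi\neq 0$ with $\Tr\xi=0$. If $m=4$
require also $\Tr\xi^2=0$, which is possible by Tsen's theorem.
The characteristic polynomial of $\xi$ is $X^m+pX+q$ with $q\ne 0$, and with
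$p=0$ if $m=2$. It is not a proper power, so $\xi$ generates $\C(C)$ over
$\C(y)$. If $p=0$ we are done. Otherwise $x=p\xi/q$ satisfies
$x^m/(x+1)=-p^m/q^{m-1}$.
\end{proof}

\begin{ques}[Zieve \cite{Zi}]
\label{q:1}
Does every curve have separated variables?
\end{ques}

A direct count of parameters does not decide this. The degrees of $A$ and $B$
are not bounded in terms of the genus, and $C$ may be one very singular
component among many. A count of parameters also says nothing about curves
over number fields, since all of them are covers of $\P^1$ with three branch
points, by Belyi's theorem. So there is a second problem.

\begin{ques}
\label{q:2}
Does every curve over $\ovl{\Q}$ have separated variables?
\end{ques}

We show that both answers are negative, and that they become negative as soon
as Proposition~\ref{prop:four} stops applying.

\begin{thm}
\label{thm:main}
Curves of genus $g\le 6$ and smooth plane curves of degree $d\le 5$ have
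separated variables. On the other hand:
\begin{enumerate}
\item for every $g\ge 7$, a very general curve of genus $g$ does not have
separated variables, and neither do the curves in a Zariski dense subset of
$\cM_g(\ovl{\Q})$;
\item for every $d\ge 6$, some smooth plane curve of degree $d$ over $\Q$
does not have separated variables, even over $\C$.
\end{enumerate}
\end{thm}

Call $C$ {\em simple} if it has no map of degree $>1$ onto a curve of positive
genus. This holds if $g\ge 2$ and the Jacobian of $C$ is simple.
In Section~\ref{sect:moduli} we deduce Theorem~\ref{thm:main} from the
following statement.

\begin{thm}
\label{thm:bound}
For every $g$ there is a constant $M(g)$ with the following property.
Let $C$ be a simple curve of genus $g$ and gonality $\gamma\ge 5$ which has
separated variables. Then there is a cover $C\ra\P^1$ of degree at most $M(g)$
with at most
$$
8+\frac{6(g-1)}{\gamma}
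$$
branch points.
\end{thm}

A general fibre of the function $A(x)=B(y)$ on $C$ is the set of edges of an
edge-transitive bipartite graph. The fixed vertices of a branch cycle define a
cut in this graph, and every edge of the cut contributes to the ramification
of $x$ or of $y$. Since such graphs have no small cuts, there are few branch
points (Section~\ref{sect:branch}). This already answers Question~\ref{q:1}.
The degree is bounded in Section~\ref{sect:degree}. The classification of
finite simple groups enters only there, through Sims' conjecture.

\begin{rem}
The closest classical result is Zariski's theorem that a general curve of
genus $g\ge 7$ has no map to $\P^1$ with solvable monodromy \cite{Za}. It has
the same threshold, and it is also proved by counting branch points.
Components of $A(x)=B(y)$ of genus $0$ or $1$ have been studied since Ritt;
see Fried \cite{F} and Bilu--Tichy \cite{BiT}. Pakovich \cite{P1}, \cite{P2}
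bounded the genus of a component from below when one of the two degrees is
large with respect to the other. In his work, as here, the exceptions come
from Galois closures of genus at most $1$. Neftin and Zieve \cite{NZ} classify
indecomposable covers of bounded genus and large degree.
Lemma~\ref{lemm:regular} below is an elementary instance of their analysis of
ramification which is close to that of a Galois cover.
As far as we know, Questions~\ref{q:1} and~\ref{q:2} were open.
\end{rem}

\section{Main construction}
\label{sect:graph}

\begin{nota}
For a permutation $\sigma$ of $\ell$ points, $c(\sigma)$ is its number of
cycles and $\ind(\sigma)=\ell-c(\sigma)$. For a cover $f$ of $\P^1$ we write
$\Bran(f)$ for the set of branch points and put
$$
\chi(f):=-2+\sum_{q\in\Bran(f)}(1-1/o_q),
$$
where $o_q$ is the order of the branch cycle at $q$. We call $f$
{\em hyperbolic} if $\chi(f)>0$, that is, if its Galois closure has genus
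$\ge 2$. In this case $\chi(f)\ge 1/42$. For positive integers $a,b$ put
$$
\la(a,b):=\frac1a-\frac1{\lcm(a,b)},\qquad \delta(a,b):=\la(a,b)+\la(b,a).
$$
Thus $\la(a,b)=0$ if $b\mid a$, and $\la(a,b)\ge 1/(2a)$ otherwise.
\end{nota}

In Sections~\ref{sect:graph}--\ref{sect:degree} the curve $C$ is as in
Theorem~\ref{thm:bound}; in particular $g\ge 2$. Put $K=\C(C)$.
A {\em separation} is a triple $(x,y,t)$ of nonconstant functions with
$K=\C(x,y)$ and $t=A(x)=B(y)$ for some rational functions $A,B$:
$$
\xymatrix{
C\ar[r]^{y}\ar[d]_{x}\ar[dr]^{t} & \P^1\ar[d]^{B}\\
\P^1\ar[r]_{A} & \P^1 .
}
$$
Since $C$ is not rational, $A$ and $B$ have degree at least $2$.

\begin{lemm}
There is a separation with $A$ and $B$ indecomposable.
\end{lemm}

\begin{proof}
Take a separation with $[K:\C(t)]$ minimal. Let $\C(x')$ be minimal among the
subfields of $\C(x)$ strictly containing $\C(t)$. If $\C(x',y)\neq K$, then
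$\C(x',y)=\C(z)$ for some $z$, because $C$ is simple. But then $(x,z,x')$ is a
separation of smaller degree. So we may replace $x$ by $x'$. Now do the same
with $y$.
\end{proof}

Fix such a separation and put $n=\deg x$, $m=\deg y$. We may assume that
$$
n\ge m\ge\gamma\ge 5 .
$$
Let $Z\ra\P^1$ be the Galois closure of $t$ and $G$ its group. Let $U$, $V$
and $E$ be the fibres of $A$, $B$ and $t$ over a general point, and put
$\ell=|U|=\deg A$. The group $G$ is primitive on $U$ and on $V$. It is
faithful and transitive on $E$, and $(x,y)$ embeds $E$ into $U\times V$.
We obtain a bipartite graph $\Gamma$ with vertices $U\sqcup V$ and edges $E$.
Vertices in $U$ have valency $n$ and vertices in $V$ have valency $m$.
By primitivity, $\Gamma$ is connected. We write $\Gamma(v)$ for the set of
neighbours of $v$, and $\partial F$ for the set of edges with exactly one end
in a set of vertices $F$.

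The relation $\Gamma(v)=\Gamma(v')$ on $V$ is $G$-invariant, so there are two
cases.
\begin{itemize}
\item {\em The complete case:} $E=U\times V$. Then $\deg A=m$, $\deg B=n$, and
the cover $y$ is the pullback of $A$ by $B$.
\item {\em The faithful case:} the sets $\Gamma(v)$, $v\in V$, are distinct.
Then $G$ is faithful on $U$, so $Z$ is the Galois closure of $A$ and $A$ is
hyperbolic.
\end{itemize}

Let $\sigma\in G$ be the branch cycle of $t$ at a point $q$. Denote by $a_u$
and $b_v$ the lengths of its cycles through $u\in U$ and $v\in V$. The cycle
through an edge $uv$ has length $\lcm(a_u,b_v)$ (Abhyankar's lemma; compare
\cite{F}). Hence the ramification divisors of $x$ and $y$ have degrees
$$
R_x(\sigma)=\sum_{uv\in E}\la(a_u,b_v),\qquad
R_y(\sigma)=\sum_{uv\in E}\la(b_v,a_u)
$$
on $t^{-1}(q)$. Summing over $\Bran(t)$, the Riemann--Hurwitz formula gives
\begin{equation}
\label{eqn:rh}
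\sum_\sigma R_x(\sigma)=2g-2+2n,\qquad \sum_\sigma R_y(\sigma)=2g-2+2m .
\end{equation}
Let $\Fix(\sigma^j)$ be the set of vertices fixed by $\sigma^j$, for $j\ge 1$.
The ends of an edge in its boundary lie in cycles of lengths $a\mid j$ and
$b\nmid a$. Therefore
\begin{equation}
\label{eqn:cut}
|\partial\Fix(\sigma^j)|\le 2j\,\bigl(R_x(\sigma)+R_y(\sigma)\bigr).
\end{equation}

\begin{lemm}
\label{lemm:flat}
In the complete case, if $A$ is not hyperbolic then
$$
m\le 84g+1,\qquad |\Bran(y)|\le 6+6(g-1)/m .
$$
The same holds with $B,x,n$ in place of $A,y,m$.
\end{lemm}

\begin{proof}
The monodromy group $H$ of $A$ is primitive of degree $m\ge5$ and contains
that of $y$. It acts faithfully on a curve of genus $\le 1$. The group $S_4$
has no faithful primitive action of degree $\ge 5$. So either $H\simeq A_5$,
or $H$ has an abelian normal subgroup $T\neq 1$ with cyclic quotient.

In the first case $m=5,6,10$, and nontrivial elements have index at least
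$2,2,4$ respectively. In the second case $T$ is regular and a point stabilizer
is cyclic. The fixed points of an element $\tau\ne1$ of this stabilizer
correspond to its centralizer in $T$. This is a proper subgroup of $T$ which
is normal in $H$, so it is trivial. Thus nontrivial elements of $H$ fix at
most one point, and an element of order $o$ has index at least
$(m-1)(1-1/o)$. The cover $y$ is hyperbolic, so
$2g-2+2m\ge (m-1)(2+1/42)$ and $m\le 84g+1$.

In both cases all branch cycles of $y$ have index at least $m/3$, and these
indices add up to $2g-2+2m$. We have not used that $n\ge m$.
\end{proof}

In the situation of Lemma~\ref{lemm:flat}, one of the covers $x,y$ satisfies
Theorem~\ref{thm:bound}. So we assume from now on:
\begin{equation}
\label{eqn:hyp}
\text{$A$ is hyperbolic, and in the complete case so is $B$.}
\end{equation}
We will show that the cover $t$ then has the required properties.

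\section{Counting branch points}
\label{sect:branch}

The proof of the next lemma uses the method of atoms, due to Mader \cite{Mad}
and Watkins \cite{W}, in the form of Hamidoune's $2$-atoms \cite{H}.

\begin{lemm}
\label{lemm:atom}
If $F$ is a set of vertices with $2\le |F\cap U|\le \ell-2$, then
$|\partial F|\ge 2n$.
\end{lemm}

\begin{proof}
For $S\subset U$ put $k_v=|\Gamma(v)\cap S|$ and
$$
h(S)=\sum_{v\in V}\min(k_v,m-k_v).
$$
Then $|\partial F|\ge h(F\cap U)$ and $h(S)=h(U\setminus S)$. By concavity,
$$
h(S\cap S')+h(S\cup S')\le h(S)+h(S').
$$
Among the sets with $2\le|S|\le\ell-2$ choose one with $h(S)$ minimal, and
then with $|S|$ minimal. We must show that $h(S)\ge 2n$. We have
$|S|\le\ell/2$. If a $G$-translate $S'$ meets $S$ in at least two points, then
$|S\cup S'|\le \ell-2$, so $h(S\cap S')\le h(S)$ and $S'=S$. Thus distinct
translates of $S$ share at most one point.

Suppose that $m/2<k_v<m$ for some $v$. The stabilizer $G_v$ is transitive on
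$\Gamma(v)$. So the distinct $G_v$-translates of $S\cap\Gamma(v)$ cover all
points of $\Gamma(v)$ equally often. As $k_v/m$ and $2k_v/m$ are not integers,
there are at least three translates. Then $3k_v-3\le m\le 2k_v-1$, which
forces $m\le 3$. We conclude that, for each $v$, either $k_v\le m/2$ or
$\Gamma(v)\subset S$. So $h(S)$ is the number of edges $uv$ with $u\in S$ and
$\Gamma(v)\not\subset S$.

If $S$ contains no $\Gamma(v)$, then $h(S)=n|S|\ge 2n$. Otherwise $|S|\ge m$,
and every $\Gamma(v)$ lies in a unique translate $S_v$ of $S$. For $u\in U$
the map $v\mapsto S_v$ on $\Gamma(u)$ is $G_u$-equivariant, so its nonempty
fibres have equal size. If it were constant, it would be constant for every
$u$, and the connectedness of $\Gamma$ would give $S=U$. Hence at least half
of the edges at each $u\in S$ are counted by $h(S)$, and
$h(S)\ge nm/2\ge 2n$.
\end{proof}

Let $\sigma_i$ be the branch cycles of $A$, and $a_{i,u}$ the length of the
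cycle of $\sigma_i$ through $u\in U$. For arbitrary positive integers $e_i$
put
$$
\chi_e=-2+\sum_i(1-1/e_i),\qquad \rho_e=\sum_{i,u}\la(e_i,a_{i,u})\ge 0 .
$$
We have $\la(a,e)-\la(e,a)=1/a-1/e$ and $\sum_i\ind(\sigma_i)=2\ell-2$, so
\begin{equation}
\label{eqn:id}
\sum_{i,u}\la(a_{i,u},e_i)=2+\ell\chi_e+\rho_e .
\end{equation}
This identity holds for every rational function of degree $\ell$.

\begin{lemm}
\label{lemm:cost}
In the complete case,
$$
\sum\bigl(R_x(\sigma)+2R_y(\sigma)\bigr)\ge 2n,
$$
where the sum is over the branch cycles at the points of $\Bran(A)$.
\end{lemm}

\begin{proof}
Put $\phi_i(e)=\sum_u\bigl(\la(a_{i,u},e)+2\la(e,a_{i,u})\bigr)\ge 0$.
The $i$-th term of the sum is $\sum_{v\in V}\phi_i(b_v)$, and $|V|=n$. So it
suffices to prove that $\sum_i\phi_i(e_i)\ge 2$ for all choices of the $e_i$.
By \eqref{eqn:id},
$$
\sum_i\phi_i(e_i)=2+\ell\chi_e+3\rho_e,
$$
which settles the case $\chi_e\ge0$. If some $e_i=1$, then already
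$\phi_i(1)=2\ind(\sigma_i)\ge2$.

In the remaining case $A$ has exactly three branch points, since it is
hyperbolic and $\chi_e<0$. There is a Galois cover $\pi:\P^1\ra\P^1$ of degree
$N=-2/\chi_e$ with indices $e_i$ over these points. The normalized pullback of
$A$ by $\pi$ is a cover of $\P^1$ of degree $\ell$ with total ramification
$N\rho_e$. None of its components has degree $1$, for otherwise $\pi$ would
factor through the hyperbolic cover $A$. A component of degree $k\ge 2$ has
total ramification at least $2k-2\ge k$. Thus $N\rho_e\ge\ell$, that is,
$\ell\chi_e+2\rho_e\ge0$.
\end{proof}

\begin{prop}
\label{prop:branch}
We have $|\Bran(t)|\le 8+6(g-1)/m$.
\end{prop}

\begin{proof}
Among the branch cycles of $t$, let $r_0$ fix at most one point of $U$, let
$r_2$ act trivially on $U$, and let $r_1$ be the number of the others.

A cycle of the first kind has index at least $(\ell-1)/2$ on $U$, and all
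indices on $U$ add up to $2\ell-2$. So $r_0\le4$, and $r_0\le 3$ if $r_1>0$.
A cycle which is trivial on $U$ is nontrivial on $V$, and
$R_x(\sigma)=m\ind(\sigma|_V)\ge m$. Each of the other cycles has
$R_x(\sigma)+R_y(\sigma)\ge n$, by \eqref{eqn:cut} and Lemma~\ref{lemm:atom}.
Hence, by \eqref{eqn:rh},
$$
n(r_1-2)+mr_2\le 4g-4+2m .
$$
If $r_1\ge2$, we use $n\ge m$ and get $r_0+r_1+r_2\le 7+4(g-1)/m$.

If $r_1\le 1$, then $r_0+r_1\le4$. In the faithful case $r_2=0$. In the
complete case Lemma~\ref{lemm:cost} and \eqref{eqn:rh} give
$2n+mr_2\le 6g-6+2n+4m$, so that $r_2\le 4+6(g-1)/m$.
\end{proof}

\section{The case of large degree}
\label{sect:degree}

We use two theorems on finite primitive permutation groups.
\begin{itemize}
\item (Jordan, see \cite[\S 3.3]{DM}.) If such a group has a nontrivial
element moving at most $k$ points, and its degree is large enough in terms of
$k$, then it contains the alternating group.
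\item (Sims' conjecture, proved in \cite{CPSS}.) If a point stabilizer has an
orbit of length $k$ on the remaining points, then its order is bounded in
terms of $k$.
\end{itemize}

Call a sequence of rational functions {\em almost regular} if the degrees tend
to infinity, the number of branch points is bounded, and for every $j\ge 1$
there is a constant $c_j$ such that the $j$-th power of every branch cycle
either fixes at most $c_j$ points or moves at most $c_j$ points.

Call a rational function of degree $\ell$ {\em special} if it has exactly
three branch cycles: an $\ell$-cycle, a permutation with two cycles of coprime
lengths, and a transposition. The first two branch points will be called
{\em long}. If the monodromy of $A$ is doubly transitive, let $g_A$ be the
geometric genus of the off-diagonal component of $A(x)=A(x')$. Put
$$
\nu_i=\frac1\ell\sum_{u,u'}\la(a_{i,u},a_{i,u'}).
$$
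The projection of this component to the $x$-line has degree $\ell-1$. As in
\eqref{eqn:rh}, we find
\begin{equation}
\label{eqn:nu}
\sum_i\nu_i=2+\frac{2g_A-4}{\ell}.
\end{equation}

\begin{lemm}
\label{lemm:regular}
Every almost regular sequence of indecomposable hyperbolic rational functions
$A$ has a subsequence whose monodromy groups are alternating or symmetric.
If $g_A$ is bounded on such a subsequence, then it has a further subsequence
of special functions.
\end{lemm}

\begin{proof}
By a diagonal argument we may assume that the number of branch points is
constant and that, for each $i$ and $j$, the same alternative eventually holds
for $\sigma_i^j$. Let $e_i$ be the least $j$ for which $\sigma_i^j$ moves a
bounded number of points, with $e_i=\infty$ if there is none. If $e_i<\infty$,
all but boundedly many points lie in cycles of length $e_i$. If $e_i=\infty$,
then $c(\sigma_i)=o(\ell)$. The formula $\sum\ind(\sigma_i)=2\ell-2$ gives
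first
$$
\sum_i(1-1/e_i)=2,
$$
and then $c(\sigma_i)=O(1)$ whenever $e_i=\infty$. Since $A$ is hyperbolic,
\begin{equation}
\label{eqn:defect}
\sigma_i^{e_i}\neq1\quad\text{for some $i$ with $e_i<\infty$.}
\end{equation}
This element moves a bounded number of points, and the first claim follows
from Jordan's theorem.

Now let $g_A$ be bounded, so that $\sum\nu_i\ra2$. For $e_i<\infty$ we have
$\nu_i=\sum_u\delta(a_{i,u},e_i)+o(1)$. If all $e_i$ were finite,
\eqref{eqn:id} would give $\sum\nu_i=2+2\rho_e+o(1)$, whereas $\rho_e$ is
bounded away from $0$ by \eqref{eqn:defect}. So the $e_i$ different from $1$
are $(\infty,\infty)$ or $(2,2,\infty)$. Put
$$
W=\sum_{e_i<\infty}\sum_u\delta(a_{i,u},e_i).
$$
A cycle of length $a$ contributes $a-1$ to $W$ if $e_i=1$. If $e_i=2$, it
contributes $a/2-1$ for even $a$ and $a/2$ for odd $a$. If $e_i=\infty$ and the
cycles of $\sigma_i$ are not all of the same length, then pairing a shorter
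cycle with a longest one gives $\nu_i\ge 1/(2c(\sigma_i))$, which is bounded
away from $0$. So for large $\ell$ we have $W\le2$, and if $W=2$ then each
$\sigma_i$ with $e_i=\infty$ has cycles of one length only.

{\em Case $(\infty,\infty)$.} Place these two branch points at $0,\infty$.
Then $A$ has $W+2$ distinct zeros and poles in all, and $W\geq 1$ by
\eqref{eqn:defect}. If $W=2$, the numbers of zeros and poles are $(2,2)$,
$(1,3)$ or $(3,1)$. Then $A$ is a power of a function of degree $2$ or $3$,
hence decomposable. So $W=1$. The two cycle lengths are coprime because $A$ is
not a power, and $A$ is special.

{\em Case $(2,2,\infty)$.} Place these points at $1,-1,\infty$. The number
$\omega$ of cycles of odd length over $\pm1$ is even. Put $z=A+\sqrt{A^2-1}$,
so that $A=(z+1/z)/2$. If $\omega=0$, then $z\in\C(x)$ and $A$ is
decomposable. By \eqref{eqn:defect}, $W\ge\omega/2+1$. Therefore
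$\omega=W=2$, and all poles of $A$ have the same order $p>1$. The double cover
$\C(x,z)$ of $\C(x)$ is rational, and all zeros and poles of $z$ on it have
order $p$. So we can write $z=\pm w^p$, where the conjugate of $w$ is $1/w$.
Then $A=\pm T_p\bigl((w+1/w)/2\bigr)$, with $T_p$ the Chebyshev polynomial and
$w+1/w\in\C(x)$. Such a function is decomposable or not hyperbolic, so this
case does not occur.
\end{proof}

The next estimate is a form of the isoperimetric inequality of Coulhon and
Saloff-Coste \cite{CS}. Let $\kappa$ be the number of vertices at distance $2$
from a vertex of $U$.

\begin{lemm}
\label{lemm:iso}
Let $F$ be a set of vertices and $s=\min(|U\cap F|,|U\setminus F|)$. Then
$|\partial F|\ge n\min(s,\kappa)/16$. The same holds with the two sides of
$\Gamma$ exchanged.
\end{lemm}

\begin{proof}
We may assume that $s=|U\cap F|\ge1$. Let $D(u,j)$ be the set of vertices of
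$U$ at distance $\le 2j$ from $u\in U$, and $\beta_j$ its size. Take the least
$j$ with $\beta_j\ge2s$. For each ordered pair $(u,u')$ with $u'\in D(u,j)$,
spread a unit of flow evenly over the shortest paths from $u$ to $u'$.
All $\ell n$ edges carry the same amount, which is at most $2j\beta_j/n$.
At least $2s(\beta_j-s)\ge s\beta_j$ units cross $\partial F$. Hence
$|\partial F|\ge ns/(2j)$.

As $\beta_j>\beta_{j-1}$, there is a geodesic meeting $U$ in
$u_0,\dots,u_j$. The sets $D(u_{3i+1},1)$, for $0\le i<\lfloor j/3\rfloor$,
are disjoint and lie in $D(u_0,j-1)$. So $\kappa(j-2)/3\le 2s$, and
$j\le 8\max(1,s/\kappa)$.
\end{proof}

\begin{prop}
\label{prop:degree}
Under the assumption \eqref{eqn:hyp}, the degree of $t$ is bounded in terms
of $g$.
\end{prop}

\begin{proof}
Suppose that we have a sequence of curves and separations with $g$ fixed and
$\deg t\ra\infty$. We pass to subsequences freely. The number of branch points
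is bounded, by Proposition~\ref{prop:branch}. By \eqref{eqn:rh} and
\eqref{eqn:cut},
\begin{equation}
\label{eqn:small}
|\partial\Fix(\sigma^j)|\le 8jgn .
\end{equation}
So Lemma~\ref{lemm:iso} shows that the functions $A$ form an almost regular
sequence whenever $\kappa\ra\infty$.

\medskip
{\em The faithful case.} Here $\deg t\le |G|\le\ell!$, so $\ell\ra\infty$.

Assume first that $\kappa$ is bounded. Then $|G_u|$ is bounded, by Sims'
conjecture. Let $\tau\ne1$ fix a point $u\in U$, and let $\tau^G$ be its
conjugacy class. The centralizer of $\tau^G$ is normal in $G$ and preserves
the set of fixed points of $\tau$ in $U$. It is therefore intransitive, hence
trivial, and $|\tau^G|!\ge|G|\ge\ell$. The proportion of points of $U$ fixed
by $\tau$ is $|\tau^G\cap G_u|/|\tau^G|$, which thus tends to $0$ uniformly in
$\tau$. By Burnside's lemma, a branch cycle of order $o$ has index at least
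$(1-\epsilon)\ell(1-1/o)$, where $\epsilon\ra0$. Hence
$(1-\epsilon)(2+\chi(A))<2$, contrary to $\chi(A)\ge1/42$.

So $\kappa\ra\infty$, and by Lemma~\ref{lemm:regular} we may assume that $G$
is the alternating or symmetric group of $U$. Then $V$ is the set of all
$m$-subsets of $U$, with $m<\ell$, and $E$ is the set of pairs $u\in v$.
The equivariant map $(u,v)\mapsto (U\setminus v)\cup\{u\}$ defines a map of
degree $\ell-m+1\ge 2$ from $C$ onto a curve. This curve is rational since $C$
is simple, so $\ell-m+1\ge\gamma$. Thus $5\le m\le\ell-4$.

The quotient of $Z$ attached to a transitive $G$-set $\Omega$ has genus
$$
\dim\Hom_G\bigl(\C[\Omega],H^0(Z,\Omega^1_Z)\bigr).
$$
By Young's rule and the monotonicity of Kostka numbers, the permutation module
of a partition $\mu$ embeds into that of any partition dominated by $\mu$.
We apply this twice. For $\mu=(\ell-2,1,1)$ and the module $\C[E]$ it gives
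$g_A\le g$. So we may assume that $A$ is special. For $\mu=(\ell-3,3)$ and the
module $\C[V]$ it shows that the curve attached to the $3$-subsets of $U$ is
rational.

On $3$-subsets, a transposition has index $\binom{\ell-2}{2}$ and an
$\ell$-cycle has $\ell^2/6+O(\ell)$ orbits. A permutation with two cycles of
coprime lengths $\ell_1,\ell_2$ has $(\ell_1^2+\ell_2^2)/6+O(\ell)$ orbits,
since the subsets meeting both cycles form $O(\ell)$ orbits. The
Riemann--Hurwitz formula gives $-2\ge \ell^2/2-\ell^2/3-O(\ell)$, a
contradiction.

\medskip
{\em The complete case.} Let $\sigma$ have order $o>1$ on $U$. Each cycle of
$\sigma$ on $V$ whose length is not divisible by $o$ is a branch point of $y$,
and there are at most $n/o$ other cycles. The Riemann--Hurwitz formula for $B$
gives $n\chi(A)\le|\Bran(y)|\le 2g+2m$. Hence
$$
m\le n\le 84(g+m).
$$
So $m\ra\infty$ and $n/m$ is bounded. By \eqref{eqn:small} and both forms of
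Lemma~\ref{lemm:iso}, the sequences $A$ and $B$ are almost regular. We may
assume that their monodromy groups are alternating or symmetric.

Observe that $\delta(a,b)$ is the mean square of the difference of the
indicator functions of $a\Z$ and $b\Z$. For any $m$ vectors $\xi_u$ and $n$
vectors $\eta_v$ in a Euclidean space, expansion around the two means shows
that
$$
\sum_{u,v}\|\xi_u-\eta_v\|^2\ge
\frac{n}{2m}\sum_{u,u'}\|\xi_u-\xi_{u'}\|^2+
\frac{m}{2n}\sum_{v,v'}\|\eta_v-\eta_{v'}\|^2 .
$$
Apply this to the indicator functions of $a_u\Z$ and $b_v\Z$, and sum over
$\Bran(t)$. By \eqref{eqn:rh} and \eqref{eqn:nu},
$$
4g-4\ge \frac nm\,(2g_A-4)+\frac mn\,(2g_B-4).
$$
So $g_A$ and $g_B$ are bounded, and we may assume that $A$ and $B$ are
special. Let their long points have types $(m)$, $(m_1,m_2)$ and $(n)$,
$(n_1,n_2)$.

At a point which is long for $A$ but not for $B$ we would have
$R_y(\sigma)\ge(m-1)(n-2)/2$, contrary to \eqref{eqn:rh}. So $A$ and $B$ have
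the same two long points. Let $P$ be the number of points of $C$ above them.
The other branch cycles of $t$ have total index $m+n$ or $m+n-2$ on $E$. Hence
$$
m+n-2-P\le 2g-2\le m+n-P,
$$
and in particular $P\ne m+n+2$. For coprime $k_1,k_2$ put
$$
\psi(k;k_1,k_2)=\gcd(k,k_1)+\gcd(k,k_2).
$$
The two terms are coprime divisors of $k$. So $\psi\le k+1$, with equality if
$k$ divides $k_1$ or $k_2$, and $\psi\le k/2+2$ otherwise.

If the types $(m)$ and $(n)$ occur at different points, then
$$
P=\psi(m;n_1,n_2)+\psi(n;m_1,m_2).
$$
As $P\neq m+n+2$, we get $2g-2\ge m/2-5$. If they occur at the same point,
then
$$
P=\gcd(m,n)+\psi(m_1;n_1,n_2)+\psi(m_2;n_1,n_2).
$$
For $n>m$ this gives $2g-2\ge n/2-4$. For $n=m$ the two partitions are
different, because $P\neq 2m+2$. By symmetry we may then assume that
$m_1\ge m_2$ and $m_1>n_1,n_2$. This gives $2g-2\ge m_1/2-5\ge m/4-5$.
Each of these inequalities contradicts $m\ra\infty$.
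\end{proof}

Lemma~\ref{lemm:flat} and Propositions~\ref{prop:branch} and~\ref{prop:degree}
together prove Theorem~\ref{thm:bound}.

\section{Moduli}
\label{sect:moduli}

We need the following specialization theorem (\cite{Mas}, \cite{No}).
Let an abelian scheme over an irreducible variety $S$ be defined over a number
field, and assume that its geometric generic fibre has endomorphism ring $\Z$.
Then so do the geometric fibres over a Zariski dense subset of $S(\ovl{\Q})$.
If the family is defined over $\Q$ and $S$ is open in an affine space, this
subset can be taken in $S(\Q)$.

The hypothesis holds for the Jacobians of all curves of genus $g$ (with a
level structure) and for those of all smooth plane curves of degree $d$.
Indeed, in both families the monodromy is Zariski dense in the symplectic
group; see \cite{B} for plane curves.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A curve of genus $g$ has gonality at most $(g+3)/2$, and a smooth plane curve
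of degree $d\ge2$ has gonality $d-1$. So the first sentence follows from
Proposition~\ref{prop:four}.

By Riemann's existence theorem, the curves which cover $\P^1$ with bounded
degree and at most $r$ branch points lie in a closed subset of $\cM_g$ of
dimension at most $r-3$. For curves of gonality $\le4$ this bound is $2g+3$.
By Theorem~\ref{thm:bound}, the simple curves of gonality $\gamma\ge5$ with
separated variables lie in a closed subset of dimension at most
\begin{equation}
\label{eqn:dim}
5+6(g-1)/\gamma ,
\end{equation}
which is less than $2g+3$. For $g\ge7$ we have $2g+3<3g-3$. So there is a
dense open subset of $\cM_g$ in which no curve with simple Jacobian has
separated variables. This proves (1).

For smooth plane curves of degree $d\ge6$ we have $\gamma=d-1\ge 5$ and
$2g-2=d(d-3)$. So \eqref{eqn:dim} is less than $3d-1$. These curves form a
subvariety of $\cM_g$ of dimension $d(d+3)/2-8>3d-1$. Hence there is a dense
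open set of forms of degree $d$ in which no curve with simple Jacobian has
separated variables. By the specialization theorem it contains such a curve
defined over $\Q$. This proves (2).
\end{proof}

\end{document}
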